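\documentclass[reqno,11pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[Thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fz}{\mathfrak z}
\newcommand{\sG}{\mathsf G}
\newcommand{\sH}{\mathsf H}
\newcommand{\sL}{\mathsf L}
\newcommand{\sM}{\mathsf M}
\newcommand{\sP}{\mathsf P}
\newcommand{\sS}{\mathsf S}
\newcommand{\sT}{\mathsf T}
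\newcommand{\sZ}{\mathsf Z}
\newcommand{\sg}{\mathsf g}
\newcommand{\ca}{\mathcal A}
\newcommand{\cc}{\mathcal C}
\newcommand{\ce}{\mathcal E}
\newcommand{\cf}{\mathcal F}
\newcommand{\ck}{\mathcal K}
\newcommand{\cl}{\mathcal L}
\newcommand{\cn}{\mathcal N}
\newcommand{\co}{\mathcal O}
\newcommand{\cw}{\mathcal W}
\newcommand{\cy}{\mathcal Y}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\one}{\mathbf 1}

\title[Lusztig sheaves and ramified endoscopy]{The generalized Springer correspondence and the fundamental lemma for ramified endoscopic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The fundamental lemma matches the unit element of an unramified $p$-adic group with the unit element of an unramified endoscopic group. For a ramified endoscopic group, all spherical functions transfer to zero. We show that the missing test functions come from Lusztig's generalized Springer correspondence. Under mild conditions on the residue field, an endoscopic group $H$ determines a central character, and transfer of Lie algebra orbital integrals carries the Lusztig sheaf of this character to the ordinary Springer sheaf of $H$, compatibly with Weyl group actions. In particular, the unit element of $H$ is the transfer of an explicit intersection cohomology complex. For split simply connected groups and large $p$, we also prove the corresponding identity on the group.
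\end{abstract}

\maketitle

\section{Introduction}

In 1984, Lusztig divided the simple equivariant perverse sheaves on the nilpotent cone $\cn$ of a reductive group into series, each parametrized by the irreducible representations of a relative Weyl group \cite{Lu}. Every character $\chi$ of the component group of the center has a distinguished series. It is induced from the principal nilpotent orbit of a Levi subgroup $L_\chi$, and its relative Weyl group is $W_\chi=N(L_\chi)/L_\chi$. For simply connected groups, Graham, Precup and Russell showed that the corresponding Lusztig sheaves $\mathbb A_\chi$ add up to the pushforward of the constant sheaf under the extended Springer resolution $\psi:\widetilde{\mathcal M}\to\cn$. They did this first for $SL_n$ \cite{GPR1} and then in all types \cite{GPR3}. For $SL_n$ they also found that the stalks of $\mathbb A_\chi$ resemble those of the Springer sheaf of a smaller group \cite{GPR2}.

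This paper attaches such smaller groups to $\mathbb A_\chi$ in every type, and proves an identity relating the two sheaves. The groups are the reductive quotients of ramified endoscopic groups, and the identity is a fundamental lemma.

Let $G$ be an unramified group over a $p$-adic field with ring of integers $\co$ and residue field $k=\mathbb F_q$, and let $H$ be an endoscopic group of $G$. When $H$ is unramified, the fundamental lemma of Ng\^o \cite{Ng}, carried to characteristic zero by Waldspurger \cite{Wa3}, says that the $\kappa$-orbital integrals of $\one_{\fg(\co)}$ are the stable orbital integrals of $\one_{\fh(\co)}$. When $H$ is ramified, these $\kappa$-orbital integrals vanish. The same happens for all spherical functions on the group \cite[\S7]{Ko1}, and for all Deligne--Lusztig functions \cite[\S2.2]{KV}. Ramified endoscopic groups occur already for $SL_2$, and they contribute to the stable trace formula. Each has a standard special parahoric subgroup $K_H$, with Lie algebra $\fk_H$ and reductive quotient $\sH$. Which function on $G$ matches this unit element?

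Our main result, Theorem~\ref{thm.main}, answers the question for Lie algebras when $p$ does not divide the order of the Weyl group and $q$ exceeds the number of roots. We attach a character $\chi$ to $H$, which is trivial exactly when $H$ is unramified. The maximal torus of $\sH$ is the connected center of $L_\chi$, and the Weyl group $W_\sH$ is a subgroup of $W_\chi$. Let $f_\chi$ be the trace of Frobenius on the intersection cohomology complex on $\fg$ that corresponds to the trivial representation of $W_\chi$. Then
\[
q^{l/2}\,O^\kappa(f_\chi)=SO(\one_{\fk_H}),
\]
where $l$ is the semisimple rank of $L_\chi$. The theorem computes the transfer of every other function in these series as well. For split $G$ and $\sH$, transfer is restriction of representations from $W_\chi$ to $W_\sH$. In that case the function counting points on the fibers of $\psi$ transfers to an explicit multiple of the function counting points on the Springer fibers of $\sH$ (Corollary~\ref{cor.springer}). Theorem~\ref{thm.group} is the version on the group: for $G$ split and simply connected and $p$ large, it gives a class function on $G(k)$ whose $\kappa$-orbital integrals are the stable orbital integrals of $\one_{K_H}$.

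The closest earlier results are due to Waldspurger and to Kazhdan and Varshavsky. Waldspurger used generalized Green functions to study endoscopy for unramified classical groups \cite{Wa2}. For general groups he described transfer on the space spanned by the cuspidal functions with nilpotent support \cite{Wa5}. Among our functions these are the case $L_\chi=G$, which occurs only in type $A$. Kazhdan and Varshavsky computed the transfer of Deligne--Lusztig functions \cite{KV}, which is the case $\chi=1$. From these papers we take the idea of applying the Fourier transform to functions whose orbital integrals are easy to compute. The compatibility of transfer with the Fourier transform depends on the unramified fundamental lemma, so Ng\^o's theorem is an input here.

The proof has two steps. We first compare orbital integrals over the generic part of the support of the Lusztig sheaf, where both sides count points on a single regular orbit. We then spread the identity to the whole Lie algebra, using the Fourier transform and an uncertainty principle for functions on a quadric. The uncertainty principle also determines all the constants, so no Gauss sum or Weil index has to be evaluated. A different uncertainty principle plays a related role in Beuzart-Plessis's proof of the Jacquet--Rallis fundamental lemma \cite{BP}.

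Section~\ref{sec.prelim} fixes notation and recalls what we need from endoscopy. Section~\ref{sec.finite} constructs the test functions. Section~\ref{sec.endo} attaches a cuspidal datum to an endoscopic group and carries out the first step. The main theorem is proved in Section~\ref{sec.main}. Section~\ref{sec.group} treats the group, and ends with examples and remaining questions.

\section{Preliminaries}\label{sec.prelim}

\subsection{Groups and functions}
Let $F$ be a finite extension of $\QQ_p$ with $p$ odd. Its ring of integers is $\co$, its maximal ideal is $\fp$, and its residue field is $k=\mathbb F_q$. Let $G$ be a connected reductive group over $\co$ with center $Z$ and a pinning $(B,T,\{E_\alpha\}_{\alpha\in\Delta})$. We write $(X^*,\Phi,X_*,\Phi^\vee)$ for its absolute root datum, $r$ for the rank of $X_*$, and $W$ for the Weyl group. Sans serif letters denote groups and Lie algebras over $k$, so $\sG$ is the special fiber of $G$ and $\sg$ is its Lie algebra. Throughout we assume
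\begin{equation}\label{e.hyp}
p\nmid |W|\qquad\text{and}\qquad q>|\Phi|.
\end{equation}
The first condition has several standard consequences. The center $Z$ is smooth. The Lie algebra $\fg$ is the sum of its center and its derived algebra, and it has a perfect invariant symmetric form $(\,,\,)$, which we fix. The centralizer in $\sG$ of a semisimple element of $\sg$ is a Levi subgroup, and the centralizer in $\sG_{ad}$ of a regular element is connected.

We identify $\Ql$ with $\C$. An intersection cohomology complex $IC(X,\cl)$ is normalized so that $\cl$ lies in degree $0$. A function on $\fg(k)$ is viewed as a function on $\fg(F)$ by pulling back to $\fg(\co)$ and extending by zero. The same convention applies to groups and to other parahorics. Fourier transforms over $F$ and over $k$ are taken with respect to a character $\vartheta$ of $F$ that is trivial on $\fp$ and nontrivial on $\co$.

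\subsection{The Kostant section}\label{sec.kostant}
Let $c:\fg\to\fc=\ft/W$ be the adjoint quotient and let $\nu=\sum_{\alpha\in\Delta}E_\alpha$. Let $N$ be a graded complement to $[\nu,\fu^-]$ in $\fb^-$. Then the maps
\[
U^-\times(\nu+N)\to\nu+\fb^-\qquad\text{and}\qquad c:\nu+N\to\fc
\]
are isomorphisms. The inverse $\epsilon$ of the second map is the \textbf{Kostant section}. The map $c$ is smooth on $\fg^{reg}$, and $(g,a)\mapsto g\cdot\epsilon(a)$ is a smooth surjection $G_{ad}\times\fc\to\fg^{reg}$. See \cite{Ri} for these statements over $\co$.

\subsection{Endoscopic groups and orbital integrals}\label{sec.orbital}
Write $\sigma_G$ for the action of $\sigma\in\operatorname{Gal}(\overline F/F)$ on $X_*$. An \textbf{endoscopic datum} consists of a character $\kappa:X_*\to\C^\times$ of finite order and a second continuous Galois action, $\sigma\mapsto\sigma_H\in W\sigma_G$. This action must fix $\kappa$ and preserve a positive system in
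\[
\Phi_H=\{\alpha\in\Phi\mid \kappa(\alpha^\vee)=1\}.
\]
The endoscopic group $H$ is the quasi-split group over $F$ with cocharacter lattice $X_*$, roots $\Phi_H$, and Galois action $\sigma_H$. Its absolute Weyl group is $W_H$. When $G$ is simply connected, every endoscopic group in the sense of \cite{LS} arises this way. Conjugating the datum by $W$ changes nothing below.

Inertia acts through $W$, so $H$ is tamely ramified by \eqref{e.hyp}. Fix an element $\sigma_0$ of inertia that topologically generates its tame quotient, and put $\theta=(\sigma_0)_H\in W$.

There is a natural finite map $\fc_H\to\fc$ over $F$. We always write $a$ for the image of a point $b\in\fc_H(F)$. We call $b$ \textbf{$G$-regular} if $a$ is regular semisimple, and \textbf{integral} if $a\in\fc(\co)$. An integral $b$ has a reduction $\bar b\in\mathsf t(\bar k)/W_H$.

A generator of $\bigwedge^rX^*$ defines an invariant volume form over $\overline F$ on each maximal torus of $G$, of $H$, or of an inner form of $H$. Its absolute value is a Haar measure $dt$ on the $F$-points. We give $G(\co)$ volume $1$, and for regular semisimple $X$ we set
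\[
O_X(f)=\Big|\prod_{\alpha\in\Phi}\alpha(X)\Big|^{1/2}\int_{G(F)/G_X(F)}f(g\cdot X)\,\frac{dg}{dt}.
\]
Orbital integrals for an inner form $H'$ of $H$ are defined in the same way, with the measure fixed in Section~\ref{sec.models}. The stable orbital integral $SO_b(f')$ is the sum of the $O_Y(f')$ over the $H'(F)$-orbits of elements $Y$ with $c_H(Y)=b$.

Let $b$ be $G$-regular, and let $T_a$ be the centralizer of $\epsilon(a)$. A lift of $b$ to $\ft(\overline F)$ identifies $X_*(T_a)$ with $X_*$, with a Galois action $\sigma_T\in W_H\sigma_H$. This action fixes $\kappa$. By Tate--Nakayama duality, $\kappa$ is thus a character of $H^1(F,T_a)$. If $X=g\cdot\epsilon(a)$ lies in $\fg(F)$, where $g\in G(\overline F)$, let $\inv(X)$ be the class of $\sigma\mapsto g^{-1}\sigma(g)$. Define
\[
O^\kappa_b(f)=\sum_X\kappa(\inv X)^{-1}\,O_X(f),
\]
where the sum is over the $G(F)$-orbits with $c(X)=a$. By Kottwitz's theorem \cite{Ko2}, the weights in this sum are the Langlands--Shelstad transfer factors, normalized by a pinning and with the discriminant term removed. (Some conventions replace $\kappa$ by $\kappa^{-1}$.) So $f'$ is a \textbf{transfer} of $f$ if $SO_b(f')=O_b^\kappa(f)$ for all $G$-regular $b$.

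\subsection{Transfer and the Fourier transform}
The restriction of $(\,,\,)$ to $\ft$ determines an invariant form on the Lie algebra of each inner form of $H$. Let $\ca$ be the space of functions $SO(f):b\mapsto SO_b(f)$ on the $G$-regular part of $\fc_H(F)$, where $f\in C_c^\infty(\fh(F))$. Waldspurger \cite{Wa1} reduced the following theorem to the unramified fundamental lemma, which is proved in \cite{Ng,Wa3}. It holds for all endoscopic groups, ramified or not; see \cite[\S4.10]{Wa4}.

\begin{Thm}[Waldspurger, Ng\^o]\label{thm.wald}
There is a linear operator $\cf$ on $\ca$ with the following properties.
\begin{enumerate}
\item There is a constant $\gamma\neq0$ such that, for all $f\in C_c^\infty(\fg(F))$, we have $O^\kappa(f)\in\ca$ and $\cf\, O^\kappa(f)=\gamma\, O^\kappa(\widehat f\,)$.
\item For each inner form $H'$ of $H$, including $H$, there is a constant $\gamma'\ne0$ such that, for all $f\in C_c^\infty(\fh'(F))$, we have $SO(f)\in\ca$ and $\cf\, SO(f)=\gamma'\,SO(\widehat f\,)$.
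\end{enumerate}
\end{Thm}

\section{Lusztig sheaves over the residue field}\label{sec.finite}

This section takes place over $k$. The constructions are Lusztig's. What matters for us is their normalization by the Kostant section.

\subsection{The cuspidal datum of a central character}
Let $\chi$ be a Frobenius-invariant character of $\sZ(\bar k)$ that is trivial on the identity component $\sZ^0$. The isogeny $\sG/\sZ^0\to\sG_{ad}$ defines a multiplicative local system $\ce_\chi$ of rank one on $\sG_{ad}$. Its trace function is the character $g\mapsto\chi(\tilde g^{-1}\Fr(\tilde g))$ of $\sG_{ad}(k)$, where $\tilde g\in\sG(\bar k)$ lifts $g$. We denote this character by $\chi$ too. By Lang's theorem it determines the original one.

Let $\Delta_\chi$ be the set of $\alpha\in\Delta$ such that the pullback of $\ce_\chi$ along the fundamental coweight $\varpi_\alpha^\vee$ is geometrically nontrivial. Let $\sP$ and $\sL=\sL_\chi$ be the corresponding standard parabolic and Levi subgroups. They are defined over $k$. Set
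\[
l=|\Delta_\chi|,\qquad \sS=\sS_\chi=Z(\sL)^0,\qquad\fz=\operatorname{Lie}\sS,\qquad W_\chi=N_\sG(\sL)/\sL .
\]
Let $\co_L\subset\cn_L$ be the principal orbit in the nilpotent cone of $\sL$. The next lemma is known (see \cite{Bo,GPR3}), and we include a short proof.

\begin{Lem}\label{lem.levi}
\begin{enumerate}
\item Let $\sL'$ be a standard Levi subgroup. Then $\chi$ is trivial on $\sZ\cap Z(\sL')^0$ if and only if $\sL'\supset\sL$.
\item Every simple factor of $\sL$ has type $A$.
\item If $x\in[\mathsf l,\mathsf l]$ is not in $\co_L$, then $\chi$ is nontrivial on $\sZ\cap Z_\sL(x)^0$.
\end{enumerate}
\end{Lem}

\begin{proof}
The torus $Z(\sL')/\sZ$ is the direct product of the images of the $\varpi_\alpha^\vee$, for the simple roots $\alpha$ outside $\sL'$. The map from $Z(\sL')^0$ to this torus is onto, with kernel $\sZ\cap Z(\sL')^0$. So $\chi$ is trivial on the kernel exactly when $\ce_\chi$ is geometrically trivial on the torus. This gives (1).

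In an irreducible root system not of type $A$, some coroot is a fundamental coweight. A component of $\Delta_\chi$ of this kind would give a coroot of the form $\varpi_\alpha^\vee+\sum_{\beta\notin\Delta_\chi}n_\beta\varpi_\beta^\vee$ with $\alpha\in\Delta_\chi$. This is impossible, since $\ce_\chi$ is trivial along every coroot. This proves (2). By (2), an element $x$ as in (3) lies in a proper Levi subalgebra of $\mathsf l$. So (3) follows from (1).
\end{proof}

By (1), the restriction of $\ce_\chi$ to $\sL/\sZ$ descends, along the orbit map of $\nu_L=\sum_{\alpha\in\Delta_\chi}E_\alpha$, to a local system on $\co_L$. Let $\cc$ be its extension by zero to $[\mathsf l,\mathsf l]$. By (3), any equivariant complex with the same central character as $\cc$ vanishes off $\co_L$. Hence, over $\bar k$, a shift of $\cc$ is the only simple $\sL$-equivariant perverse sheaf on $[\mathsf l,\mathsf l]$ with this central character. In particular $\cc$ is cuspidal, and it is geometrically isomorphic to its Fourier transform.

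\subsection{The functions $R_{\tau,z}$}\label{sec.functions}
Let $\cy=\{(x,z)\in\sg\times\fz\mid c(x)=c(z)\}$, and consider the proper surjection
\[
\pi:\sG\times^\sP(\fz+\cn_L+\mathsf u_P)\to\cy,\qquad[g,z+n+u]\mapsto(g\cdot(z+n+u),z).
\]
Pulling $\cc$ back through the coordinate $n$ gives an equivariant sheaf $\widetilde\cc$ on the source. Set $\ck=\pi_*\widetilde\cc$. Up to shift, the restriction of $\ck$ to $\cn\times\{0\}$ is the Lusztig sheaf $\mathbb A_\chi$.

Let $\fz^\circ$ be the set of $z\in\fz$ whose centralizer is $\sL$. The group $W_\chi$ acts freely on $\fz^\circ$. By comparing dimensions of centralizers, we see that
\begin{equation}\label{e.conj}
\text{if } z\in\fz^\circ,\ z'\in\fz \text{ and } c(z)=c(z'),\text{ then } z'\in W_\chi z.
\end{equation}
Let $\cy^\circ$ be the set of $(x,z)\in\cy$ with $x$ regular and $z\in\fz^\circ$. The map $\pi$ is an isomorphism over $\cy^\circ$, so $\ck$ restricts to a local system $\cl$ of rank one there. Let $\sg_\chi$ and $\sg_\chi^\circ$ be the images of $\cy$ and $\cy^\circ$ under the finite map $\mathrm{pr}:\cy\to\sg$. Then $\cy^\circ\to\sg^\circ_\chi$ is a $W_\chi$-torsor, and $\mathrm{pr}_*\ck=IC(\sg_\chi,\mathrm{pr}_*\cl)$; see \cite[Proposition 4.5]{Lu} and \cite[Chapter 5]{Le}. Pushforward by a finite map is perverse exact and conservative. Therefore $\ck=IC(\cy,\cl)$.

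\begin{Lem}\label{lem.normalize}
Define $m:\sG_{ad}\times\fz^\circ\to\cy^\circ$ by $m(g,z)=(g\cdot\epsilon(c(z)),z)$. Then $m^*\cl\cong\ce_\chi\boxtimes\Ql$ over $k$.
\end{Lem}

\begin{proof}
The coordinate $n$ of $z+\nu$ is $\nu_L$. So the pullback of $\widetilde\cc$ under $(g,z)\mapsto[g,z+\nu]$ is $\ce_\chi\boxtimes\Ql$. By Section~\ref{sec.kostant}, $\epsilon(c(z))=u(z)\cdot(z+\nu)$ for a morphism $u:\fz\to\mathsf U^-$. The lemma follows because $\ce_\chi$ is multiplicative and trivial on $\mathsf U^-$.
\end{proof}

The map $m$ is smooth with connected fibers, so $m^*$ is fully faithful on local systems. Moreover, $m$ commutes with $W_\chi\rtimes\langle\Fr\rangle$, where $W_\chi$ acts on the coordinate $z$ alone. The evident action of this group on $\ce_\chi\boxtimes\Ql$ therefore gives an action on $\cl$, and hence on $\ck$. In particular $\cl$ descends to a local system $\cl_\chi$ on $\sg_\chi^\circ$. We define
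\[
f_\chi=\text{the trace of Frobenius on }IC(\sg_\chi,\cl_\chi).
\]

Let $\cw=W_\chi\Fr$. Each $\tau\in\cw$ is a Frobenius map on $\sS$ and on $\fz$, with fixed points $\sS^\tau$ and $\fz^\tau$. Put
\[
\Xi=\{(\tau,z)\mid\tau\in\cw,\ z\in\fz^\tau\}.
\]
The group $W_\chi$ acts on $\Xi$ by $v(\tau,z)=(v\tau v^{-1},vz)$. For $(\tau,z)\in\Xi$, for $x\in\sg(k)$, and for a function $\phi$ on $\Xi$, set
\[
R_{\tau,z}(x)=\tr(\tau,\ck_{(x,z)}),\qquad R(\phi)=\frac1{|W_\chi|}\sum_{(\tau,z)\in\Xi}\phi(\tau,z)R_{\tau,z}.
\]
The $R_{\tau,0}$ are the \textbf{generalized Green functions} of the series. For a function $\phi$ on $\fz^\tau$ we write $\widehat\phi(z)=\sum_{z'\in\fz^\tau}\phi(z')\vartheta((z,z'))$. Applying this for each $\tau$ defines $\widehat\phi$ for functions on $\Xi$. We write $\delta_z$ for the characteristic function of a point.

\begin{Prop}\label{prop.R}
Let $(\tau,z)\in\Xi$.
\begin{enumerate}
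\item $R_{\tau,z}$ depends only on the $W_\chi$-orbit of $(\tau,z)$, and is supported on $c^{-1}(c(z))$. For $g\in\sG_{ad}(k)$ we have $R_{\tau,z}(g\cdot x)=\chi(g)R_{\tau,z}(x)$.
\item $R(1)=f_\chi$.
\item If $z\in\fz^\circ$, then $R_{\tau,z}$ takes the value $1$ at $\epsilon(c(z))$. Its support is the $\sG_{ad}(k)$-orbit of this point, which has $q^{-l}|\sG(k)|/|\sS^\tau|$ elements.
\item If $z\in\fz^\circ$, then the Fourier transform of $R_{\tau,z}$ is a nonzero multiple of $\sum_{z'\in\fz^\tau}\widehat{\delta_z}(z')R_{\tau,z'}$.
\end{enumerate}
\end{Prop}

\begin{proof}
The equivariance properties in (1) hold for $\cl$ by construction, and they pass to its intersection cohomology extension. Part (2) holds because $IC(\sg_\chi,\cl_\chi)=(\mathrm{pr}_*\ck)^{W_\chi}$.

Let $z\in\fz^\circ$. The restriction $\ck_z$ of $\ck$ to $\sg\times\{z\}$ is the parabolic induction of $\delta_z\boxtimes\cc$. Since the centralizer of $z$ is $\sL$, it is a shifted simple perverse sheaf that vanishes off the regular orbit. By Lang's theorem, the $k$-points of this orbit form one $\sG_{ad}(k)$-orbit. The connected centralizer of such a point is the product of $\sS$, with Frobenius $\tau$, and a unipotent group of dimension $l$. Together with Lemma~\ref{lem.normalize}, this proves (3).

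The Fourier--Deligne transform commutes with parabolic induction \cite[Chapter 5]{Le}. So over $\bar k$, and up to shift, the transform of $\ck_z$ is $\mathrm{pr}_*(\ck\otimes\cl_z)$. Here $\cl_z$ is the Artin--Schreier sheaf of the function $(x,z')\mapsto(z,z')$. Both complexes have Frobenius structures coming from $\tau$. Their trace functions are, up to sign, the two functions in (4). Since the complexes are simple, the two structures differ by a scalar.
\end{proof}

When $\chi=1$ we have $\sL=\sT$ and $f_\chi=1$. Then $\mathrm{pr}_*\ck$ is the Grothendieck--Springer sheaf, and the $R_{\tau,0}$ are the ordinary Green functions. For another reductive group $\sH$ over $k$, the symbols $\cw_\sH$, $\Xi_\sH$, $R^\sH_{\tau,z}$ and $R^\sH(\phi)$ always refer to this case.

\subsection{An uncertainty principle}
The following lemma is the only place where the size of $q$ matters.

\begin{Lem}\label{lem.uncertainty}
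Let $\phi$ be a function on $\fz^\tau$ that is supported on a quadric $\{z\mid(z,z)=t\}$. If $\widehat\phi$ vanishes on $\fz^\tau\cap\fz^\circ$, then $\phi=0$.
\end{Lem}

\begin{proof}
The complement of $\fz^\circ$ in $\fz$ is a union of $n\le|\Phi|/2$ hyperplanes. The space $\fz$ and each of these hyperplanes are fixed spaces of subgroups of $W$. The form is nondegenerate on them, since $p\nmid|W|$. So each hyperplane is $v^\perp$ for some $v\in\fz$ with $(v,v)\neq0$. A point of $\fz^\tau\cap v^\perp$ is orthogonal to the span of the vectors $\tau^jv$. This span is $\tau$-stable and is not totally isotropic, so it contains an anisotropic vector of $\fz^\tau$. Hence $\widehat\phi$ is supported on $\bigcup_{i=1}^nv_i^\perp$, for anisotropic vectors $v_i\in\fz^\tau$.

Let $A_i$ be the operator that averages over lines parallel to $v_i$. Then $\widehat{A_i\phi}=\one_{v_i^\perp}\widehat\phi$. Each such line meets the quadric in at most two points. The Cauchy--Schwarz inequality therefore gives $\|A_i\phi\|^2\le\frac2q\|\phi\|^2$. By Plancherel's formula,
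\[
\|\phi\|^2\le\sum_{i=1}^n\|A_i\phi\|^2\le\frac{|\Phi|}q\|\phi\|^2 .
\]
Since $q>|\Phi|$, we conclude that $\phi=0$.
\end{proof}

\section{The cuspidal datum of an endoscopic group}\label{sec.endo}

Fix an endoscopic datum. In this section we attach a character $\chi$ to it and identify $\sS_\chi$ with the maximal torus of the reductive quotient of $H$. We then compare orbital integrals over $\fz^\circ$.

\subsection{The central character}
Write $\kappa=\exp(2\pi i\,x)$ with $x\in X^*\otimes\QQ$. Up to sign, the Tate--Nakayama pairing with $\kappa$ on $H^1(F,T_a)$ is cup product with the cocycle $\sigma\mapsto\sigma_Tx-x\in X^*$. For $w\in W_H$ we have $wx-x\in\Z\Phi$. So the image of this cocycle in $X^*(Z)=X^*/\Z\Phi$ is the image of
\[
\xi_\sigma=\sigma_Hx-x.
\]
The restriction of $\kappa$ to $H^1(F,Z)$ is therefore independent of $b$. We define $\chi$ to be the composition
\[
\sZ(\bar k)\to H^1(k,\sZ)=H^1(\co,Z)\to H^1(F,Z)\xrightarrow{\ \kappa\ }\C^\times,
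\]
where the first map sends $z$ to the cocycle with value $z$ at $\Fr$. This character is Frobenius-invariant, and it is trivial on $\sZ^0$ by Lang's theorem. An element $g\in G_{ad}(\co)$ lifts to $G$ over an unramified extension of $\co$. Hence
\begin{equation}\label{e.equivariance}
\kappa(\inv(g\cdot X))=\chi(\bar g)\,\kappa(\inv X).
\end{equation}

The alcove argument in the next proof is of the kind used to classify almost commuting pairs in \cite{BFM}.

\begin{Prop}\label{prop.torus}
After conjugating the endoscopic datum by $W$, we have $X_*(\sS_\chi)=X_*^\theta$, and no root of $H$ is a root of $\sL_\chi$. In particular, $\chi=1$ if and only if $H$ is unramified.
\end{Prop}

\begin{proof}
Put $\xi=\theta x-x\in X^*$. We first show that $\chi$ and $\xi$ have the same kernel on $\sZ(\bar k)$. On inertia, $\sigma\mapsto\xi_\sigma$ is a homomorphism to $X^*(Z)$. Its image is Galois-stable and is generated by $\xi$. So both kernels are Frobenius-stable. Let $A\subset\sZ(\bar k)$ be any finite Frobenius-stable subgroup, viewed as an unramified Galois module of order prime to $p$. Under local duality, the unramified classes in $H^1(F,A)$ and in $H^1(F,X^*(A))$ are exact annihilators of each other \cite[II.5.5]{Se}. Thus $\chi|_A=1$ if and only if the class of $(\xi_\sigma|_A)$ is unramified, that is, if and only if $\xi|_A=1$. This proves the claim.

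Write $\xi=\sum_{\alpha\in\Delta}a_\alpha\alpha$ with $a_\alpha\in\QQ$. Let $\sL_J$ be the standard Levi subgroup of a subset $J\subset\Delta$. The characters of $\sT$ that are trivial on $\sZ\cap Z(\sL_J)^0$ form the group $\Z\Phi+(X^*\cap\QQ J)$. By the claim and Lemma~\ref{lem.levi}(1),
\[
\Delta_\chi=\{\alpha\in\Delta\mid a_\alpha\notin\Z\}.
\]

Conjugate the datum so that a generic element of $X_*^\theta$ is dominant, and now let $J$ be the set of simple roots vanishing on $X_*^\theta$. Then $\theta\in W_J$, the lattice $X_*^\theta$ is the annihilator of $J$, and $\theta$ fixes no nonzero vector in the span of $J$. The sum over the $\theta$-orbit of a root of $H$ is nonzero, because $\theta$ preserves a positive system in $\Phi_H$. So no root of $H$ lies in the span of $J$. It remains to show that $J=\Delta_\chi$. Since $\theta\in W_J$, we have $a_\alpha=0$ for $\alpha\notin J$.

Let $\Phi'$ be an irreducible component of the root system generated by $J$. Let $x'$, $\xi'$ and $\theta'$ be the components of $x$, $\xi$ and $\theta$ along its real span. Then $\xi'=\theta'x'-x'$ is a weight of $\Phi'$. The point $x'$ lies on no hyperplane $\langle\,\cdot\,,\alpha^\vee\rangle\in\Z$ with $\alpha\in\Phi'$, so it lies in an open alcove. The map $y\mapsto\theta'y-\xi'$ belongs to the extended affine Weyl group and fixes $x'$. It therefore stabilizes this alcove. It has no other fixed point, so it permutes the vertices in a single cycle.

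An affine Dynkin diagram with such a symmetry has type $\widetilde A_{d-1}$. In that case the stabilizer of the alcove is isomorphic to the weight lattice modulo the root lattice, which is cyclic of order $d$. Our map has order $d$, so $\xi'$ generates this group. Hence the coefficients of $\xi'$ are congruent modulo $\Z$ to $jm/d$ for $1\le j<d$, where $m$ is prime to $d$. None of these is an integer.
\end{proof}

From now on the datum is normalized as in the proposition, and the notation of Section~\ref{sec.finite} refers to this $\chi$.

\subsection{Integral models of $H$}\label{sec.models}
Let $E/F$ be a finite tame Galois extension that splits $H$, with group $\Gamma$ and inertia subgroup $I$. Since $\co_E$ has an element of trace $1$, taking $\Gamma$-invariants is exact on $\co_E$-modules with a semilinear action. Let $\mathbf H$ be the split group over $\co_E$ with the root datum of $H$, and let $\mathbf h$ be its Lie algebra. A \textbf{model} is a semilinear action of $\Gamma$ on $\mathbf H$ that induces $\sigma_H$ on the based root datum.

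Given a model, the generic fiber descends to an inner form $H'$ of $H$. The identity component of the $I$-fixed points in the special fiber descends to a reductive group $\sH'$ over $k$. Set
\[
\fk'=\mathbf h^\Gamma,\qquad\fk'_+=(\fp_E\mathbf h)^\Gamma,
\]
so that $\fk'/\fk'_+=\mathsf h'(k)$. The preimage $K'$ of $\sH'(k)$ in $\mathbf H(\co_E)^\Gamma$ is a parahoric subgroup, and we give it volume $1$. The corresponding measure on $\fh'(F)$ gives $\fk'_+$ volume $|\sH'(k)|^{-1}$. The \textbf{standard model} is the one preserving a pinning. For it $H'=H$, and we write $\sH$, $\fk_H$ and $K_H$. The other models are needed only for Section~\ref{sec.group}.

The invariant form on $\mathbf h$ is perfect. If $Y\in\fh'(F)$ satisfies $(Y,\fk')\subset\fp$, then $\operatorname{Tr}_{E/F}(Y,\mathbf h)\subset\fp$, and so $(Y,\mathbf h)\subset\fp_E$ by tameness. Hence $\fk'_+$ is the annihilator of $\fk'$. It follows that, for functions on $\mathsf h'(k)$, the Fourier transforms over $F$ and over $k$ agree up to a nonzero constant. The same holds for $\fg$.

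By Steinberg's results on fixed points \cite[\S\S7--8]{St2} and Proposition~\ref{prop.torus}, the group $\sH$ has maximal torus $\sS$ and Weyl group $W_\sH=W_H^\theta$. The elements of $W_\sH$, the $\sigma_H$, and the $\sigma_G$ all preserve $X_*(\sS)$. Therefore
\[
W_\sH\subset W_\chi,\qquad\cw_\sH\subset\cw,\qquad\Xi_\sH\subset\Xi.
\]
For an arbitrary model, the centralizer in $\mathbf H_{\bar k}$ of a maximal torus of $\sH'$ is a maximal torus contained in an $I$-stable Borel subgroup. This identifies the torus of $\sH'$ with $\sS$, uniquely up to $W_\sH$, and gives $\Xi_{\sH'}\subset\Xi_\sH$. By Proposition~\ref{prop.torus}, each $z\in\fz^\circ$ is regular in $\mathbf h_{\bar k}$.

\subsection{Orbital integrals on the regular locus}
We compute orbital integrals as densities on the adjoint quotient, in the manner of \cite{FLN}. Taking $H=G$ in the next lemma gives the statement for $G$ itself, with $r'=r$.

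\begin{Lem}\label{lem.density}
Fix a model, and let $r'$ be the rank of $\sH'$. Let $f$ be a function on $\mathsf h'(k)$ supported on elements that are regular in $\mathbf h_{\bar k}$. For integral regular semisimple $b$,
\[
SO_b(f)=\frac{q^{(r+r')/2}}{|\sH'(k)|}\sum_{c_H(y)=\bar b}f(y).
\]
\end{Lem}

\begin{proof}
Apply Section~\ref{sec.kostant} to the standard model. By exactness of invariants, we may choose the complement $N$ to be $\Gamma$-stable. This identifies the adjoint quotient of $\mathbf h$ with $N$, and the integral points of $\fc_H(F)$ with $N^\Gamma$. Let $\omega$ be a generator of the top exterior power of the dual of $N$. Its pullback to the Cartan subalgebra is $\prod_{\alpha\in\Phi_H^+}\alpha$ times an integral generator of the top forms. The Weyl integration formula thus says that the pushforward of the measure $f\,dY$ under $c_H$ is $SO_b(f)\,|\omega|$.

Put $N_+=(\fp_EN)^\Gamma$, and let $Y\in\fk'$ have regular reduction. For $n\geq1$ and $Y'\in\fp_E^n\mathbf h$, we have
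\[
c_H(Y+Y')\equiv c_H(Y)+(dc_H)_Y(Y')\pmod{\fp_E^{n+1}N}.
\]
The differential is surjective, and it remains so on the $\Gamma$-invariants of each graded piece. By induction on $n$, the map $c_H$ carries the uniform probability measure on $Y+\fk'_+$ to the uniform probability measure on $c_H(Y)+N_+$. Since $SO_b(f)$ is locally constant in $b$, it remains to show that $N_+$ has volume $q^{-(r+r')/2}$.

We may compute the exponent after an unramified base change. Let $e=|I|$, and choose a uniformizer $\varpi_E$ and a basis $n_1,\dots,n_r$ of $N$ that are eigenvectors for $I$. Then $N_+$ has a basis $\varpi_E^{j_i}n_i$ with $1\le j_i\le e$. In $\mathbf h$ we have $\ft\oplus\fu^-=N\oplus[\nu,\fu^-]$, and $\operatorname{ad}\nu$ is injective on $\fu^-$. So the eigenvalues of $\sigma_0$ on $N/\fp_EN$ are those of $\theta$ on $X_*\otimes\bar k$. The eigenvalue $1$ occurs $r'$ times, and the multiset of the others is stable under inversion. Hence $\sum_i j_i/e=r'+(r-r')/2$, as required.
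\end{proof}

For $z\in\fz$, let $e_z$ be the characteristic function of the set of integral $G$-regular $b$ with $\bar b=c_H(z)$. If $(\tau,z)\in\Xi_\sH$, then $e_z\ne0$, since $G$-regular points are dense. For $\tau\in\cw$, let $V_\tau$ be a set of representatives for
\[
W_\sH\backslash\{v\in W_\chi\mid v\tau v^{-1}\in\cw_\sH\}.
\]

\begin{Prop}\label{prop.generic}
Let $(\tau,z)\in\Xi$ with $z\in\fz^\circ$.
\begin{enumerate}
\item If $(\tau,z)\in\Xi_{\sH'}$, then $SO(R^{\sH'}_{\tau,z})=q^{r-l/2}|\sS^\tau|^{-1}e_z$.
\item If $(\tau,z)$ and $(\tau',z')$ lie in $\Xi_\sH$ and $c_H(z)=c_H(z')$, then they are $W_\sH$-conjugate.
\item $q^{l/2}\,O^\kappa(R_{\tau,z})=\sum_{v\in V_\tau}SO\big(R^\sH_{v(\tau,z)}\big)$.
\end{enumerate}
\end{Prop}

\begin{proof}
The function $R^{\sH'}_{\tau,z}$ is the characteristic function of an orbit with $|\sH'(k)|/|\sS^\tau|$ elements. Since $r'=r-l$, part (1) follows from Lemma~\ref{lem.density}.

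In (2) we have $z'=uz$ with $u\in W_H$. The element $u^{-1}\theta u\theta^{-1}$ of $W_H$ fixes $z$, so it is trivial. Thus $u\in W_\sH$. Since $W_\chi$ acts freely on $\fz^\circ$, we also have $\tau'=u\tau u^{-1}$.

Both sides of (3) vanish unless $b$ is integral and $\bar a=c(z)$, so assume this. Let $X\in\fg(\co)$ satisfy $c(X)=a$ and $R_{\tau,z}(X)\ne0$. By Proposition~\ref{prop.R}(3), and Hensel's lemma for the smooth map $G_{ad}\times\fc\to\fg^{reg}$, we have $X=g\cdot\epsilon(a)$ with $g\in G_{ad}(\co)$. By \eqref{e.equivariance},
\[
\kappa(\inv X)^{-1}R_{\tau,z}(X)=\chi(\bar g)^{-1}\chi(\bar g)=1.
\]
So $O_b^\kappa(R_{\tau,z})$ is the stable orbital integral of $|R_{\tau,z}|$ at $a$. By Lemma~\ref{lem.density} for $G$, it equals $q^{r-l}|\sS^\tau|^{-1}$.

By (1), it now suffices to show that $\bar b=c_H(vz)$ for exactly one $v\in V_\tau$. The Kostant section of $H$ gives $Y\in\fk_H$ with $c_H(Y)=b$. The semisimple part of $\bar Y$ lies in a rational Cartan subalgebra. Hence $\bar b=c_H(z')$ for some $(\tau',z')\in\Xi_\sH$. By \eqref{e.conj} and freeness, $(\tau',z')=v(\tau,z)$ for a unique $v\in W_\chi$. By (2), the coset $W_\sH v$ is determined by $\bar b$.
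\end{proof}

\section{Endoscopic transfer of Lusztig sheaves}\label{sec.main}

We now remove the assumption $z\in\fz^\circ$ from Proposition~\ref{prop.generic}. For a function $\eta$ on $\Xi_\sH$, put
\[
\Sigma(\eta)=\sum_{(\tau,z)\in\Xi_\sH}\eta(\tau,z)\,SO(R^\sH_{\tau,z})\in\ca .
\]
If $v\in W_\chi$ and $v\tau v^{-1}\in\cw_\sH$, let $v_*$ be the linear map from functions on $\fz^\tau$ to functions on $\Xi_\sH$ that sends $\delta_z$ to $\delta_{v(\tau,z)}$. It commutes with the Fourier transform.

\begin{Prop}\label{prop.rigid}
Let $\tau\in\cw$, and let $V$ be a set of elements $v\in W_\chi$ with $v\tau v^{-1}\in\cw_\sH$. Let $\Psi$ be a linear map from functions on $\fz^\tau$ to $\ca$. Suppose that
\begin{enumerate}
\item[(a)] for every $z$, the function $\Psi(\delta_z)$ vanishes at $b$ unless $b$ is integral and $\bar a=c(z)$;
\item[(b)] for $z\in\fz^\circ$, the function $\cf\Psi(\delta_z)$ is a nonzero multiple of $\Psi(\widehat{\delta_z})$;
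\item[(c)] for $z\in\fz^\circ$, we have $\Psi(\delta_z)=\sum_{v\in V}\Sigma(v_*\delta_z)$.
\end{enumerate}
Then the equality in \textup{(c)} holds for all $z\in\fz^\tau$.
\end{Prop}

\begin{proof}
Each map $\Sigma\circ v_*$ satisfies (a) and (b), by Proposition~\ref{prop.R} for $\sH$ and Theorem~\ref{thm.wald}(2). Put $\Psi'=\Psi-\sum_v\Sigma\circ v_*$. This map satisfies (a) and kills $\delta_z$ for $z\in\fz^\circ$. So by \eqref{e.conj}, every function in its image vanishes at the integral points $b$ with $\bar a\in c(\fz^\circ)$.

Fix $z\in\fz^\tau\cap\fz^\circ$. We claim that $\Psi'(\widehat{\delta_z})=0$. Apply $\cf$ to (c), and use (b) on both sides. We obtain $\Psi(\widehat{\delta_z})=\sum_vc_v\,\Sigma(v_*\widehat{\delta_z})$ for some constants $c_v$. Let $\eta$ be the average over $W_\sH$ of $\sum_v(c_v-1)v_*\delta_z$. Then
\[
\Psi'(\widehat{\delta_z})=\Sigma(\widehat\eta).
\]
Let $(\tau',z')\in\Xi_\sH$ with $z'\in\fz^\circ$, and evaluate this identity at a point $b$ with $e_{z'}(b)=1$. The left side is zero. By Proposition~\ref{prop.generic}(1) and (2), the right side is a positive multiple of $\widehat\eta(\tau',z')$. So $\widehat\eta$ vanishes at all such pairs. On the other hand, $\eta$ is supported on pairs $(\tau',z')$ with $(z',z')=(z,z)$. Lemma~\ref{lem.uncertainty} gives $\eta=0$, which proves the claim.

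Now let $Q\subset\fz^\tau$ be a level set of the quadratic form. The value $(z',z')$ is determined by $c(z')$. So by (a), $\Psi'(\one_Q\phi)$ is the product of $\Psi'(\phi)$ with a function of $\bar a$. The claim then gives
\[
\Psi'(\one_Q\widehat{\delta_z})=0\qquad\text{for all }z\in\fz^\tau\cap\fz^\circ.
\]
The functions $\one_Q\widehat{\delta_z}$ span all functions on $Q$. Indeed, if a function $\phi$ on $Q$ pairs to zero with each of them, then $\widehat\phi$ vanishes on $\fz^\tau\cap\fz^\circ$, and $\phi=0$ by Lemma~\ref{lem.uncertainty}. The level sets cover $\fz^\tau$, so $\Psi'=0$.
\end{proof}

We can now prove the main theorem.

\begin{Thm}\label{thm.main}
Let $G$ be a connected reductive group over $\co$ satisfying \eqref{e.hyp}. Let $H$ be any endoscopic group of $G$, let $\chi$ be its central character, and let $l=|\Delta_\chi|$. For every $W_\chi$-invariant function $\phi$ on $\Xi$ and every $G$-regular $b\in\fc_H(F)$,
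\[
q^{l/2}\,O^\kappa_b(R(\phi))=SO_b\big(R^\sH(\phi|_{\Xi_\sH})\big).
\]
In particular,
\[
q^{l/2}\,O^\kappa_b(f_\chi)=SO_b(\one_{\fk_H}).
\]
The functions $R(\phi)$ attached to any character $\chi'\neq\chi$ transfer to zero.
\end{Thm}

\begin{proof}
Fix $\tau\in\cw$ and define $\Psi(\delta_z)=q^{l/2}O^\kappa(R_{\tau,z})$. By Theorem~\ref{thm.wald}(1) and Proposition~\ref{prop.R}, this map takes values in $\ca$ and satisfies (a) and (b). By Proposition~\ref{prop.generic}(3) it satisfies (c) with $V=V_\tau$. Hence, for all $(\tau,z)\in\Xi$,
\begin{equation}\label{e.main}
q^{l/2}\,O^\kappa(R_{\tau,z})=\frac1{|W_\sH|}\sum_{\substack{v\in W_\chi\\ v(\tau,z)\in\Xi_\sH}}SO\big(R^\sH_{v(\tau,z)}\big).
\end{equation}
Multiply by $\phi(\tau,z)/|W_\chi|$ and sum over $\Xi$. Each element of $\Xi_\sH$ appears once for each $v\in W_\chi$, and we obtain the first identity. The second is the case $\phi=1$, by Proposition~\ref{prop.R}(2).

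By \eqref{e.equivariance}, $O^\kappa(f\circ\operatorname{Ad}g)=\chi(\bar g)O^\kappa(f)$ for all $g\in G_{ad}(\co)$. The last assertion now follows from Proposition~\ref{prop.R}(1).
\end{proof}

Thus the single function $\sum_{\chi}q^{|\Delta_\chi|/2}f_\chi$, summed over the Frobenius-invariant characters, transfers to the unit element of every endoscopic Lie algebra.

\begin{Cor}\label{cor.springer}
Suppose that $G$ is split, semisimple and simply connected, and that $\sH$ is split.
\begin{enumerate}
\item For a representation $\rho$ of $W_\chi$, let $f_\rho$ be the trace function of $\operatorname{Hom}_{W_\chi}(\rho,\mathrm{pr}_*\ck)$. Define $f^\sH_\rho$ in the same way from the Grothendieck--Springer sheaf of $\sH$ and the restriction of $\rho$ to $W_\sH$. Then $f^\sH_\rho$ is a transfer of $q^{l/2}f_\rho$.
\item Let $\psi$ be the extended Springer resolution of $\sG$, and let $\mu$ be the Springer resolution of $\sH$. Then the function $y\mapsto[W_\chi:W_\sH]\,\#\mu^{-1}(y)(k)$ is a transfer of $x\mapsto q^{l/2}\,\#\psi^{-1}(x)(k)$.
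\end{enumerate}
\end{Cor}

\begin{proof}
For (1), apply the theorem to $\phi(w\Fr,z)=\tr\rho(w^{-1})$.

For (2), recall from \cite{GPR1} that $\widetilde{\mathcal M}=\sG\times^{\mathsf B}(\mathcal V\times_{\mathcal V_{ad}}\mathsf u)$. Here $\mathcal V_{ad}=\mathsf u/[\mathsf u,\mathsf u]$ contains $\sT_{ad}$ as the orbit of $\nu$, and $\mathcal V$ is the normalization of $\mathcal V_{ad}$ in $\sT$. The pushforward of the constant sheaf from $\mathcal V$ is therefore the sum of the underived direct images of the sheaves $\ce_{\chi'}|_{\sT_{ad}}$. So the number of $k$-points of $\mathcal V$ over $\sum_\alpha y_\alpha E_\alpha$ is
\[
\sum_{\chi'}\ \prod_{\alpha\in\Delta_{\chi'}}\chi'(\varpi_\alpha^\vee(y_\alpha)).
\]
The sum is over the Frobenius-invariant characters, and a factor with $y_\alpha=0$ is zero. The open subset of $\sG\times^{\mathsf B}\mathsf u$ where $y_\alpha\neq0$ for all $\alpha\in\Delta_\chi$ maps bijectively to $\sG\times^\sP(\co_L+\mathsf u_P)$, because a principal nilpotent element of $\mathsf l$ lies in a unique Borel subalgebra (compare \cite[\S4]{GPR1}). Under this map the term for $\chi$ becomes the trace function of $\widetilde\cc$. The same holds for each $\chi'$. Hence $\#\psi^{-1}(x)(k)$ is the sum over $\chi'$ of the functions $R_{\Fr,0}(x)$. Only the term for $\chi$ has nonzero transfer. Now use \eqref{e.main}, noting that $\Fr$ commutes with $W_\chi$ and that $R^\sH_{\Fr,0}(y)=\#\mu^{-1}(y)(k)$.
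\end{proof}

The same argument shows that the model of $H$ does not matter.

\begin{Cor}\label{cor.models}
For any model and any $(\tau,z)\in\Xi_{\sH'}$, we have $SO(R^{\sH'}_{\tau,z})=SO(R^\sH_{\tau,z})$.
\end{Cor}

\begin{proof}
Apply Proposition~\ref{prop.rigid} with $\Psi(\delta_z)=SO(R^{\sH'}_{\tau,z})$ and $V=\{1\}$. Conditions (a) and (b) follow from Proposition~\ref{prop.R} and Theorem~\ref{thm.wald}(2). Condition (c) is Proposition~\ref{prop.generic}(1).
\end{proof}

\section{The fundamental lemma on the group}\label{sec.group}

In this section $G$ is split, semisimple and simply connected, so centralizers of semisimple elements of $G$ are connected. We use the exponential map for $G$, for the standard model of $H$, and for the connected centralizers in them of elements of finite order prime to $p$. We assume that $p>C e_F$, where $e_F$ is the ramification index of $F/\QQ_p$ and $C$ is a large constant depending only on $\Phi$. Only finitely many root data occur, and we may take $E/F$ with ramification index equal to the order of $\theta$. So the usual estimates in a faithful representation apply (see \cite[Appendix B]{DR}). In each case $\exp$ maps the integral elements with nilpotent reduction bijectively onto those with unipotent reduction. It commutes with conjugation and reduction, and it preserves measures and absolute values of discriminants.

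Let $\epsilon:T/W\to G$ now denote a Steinberg section over $\co$ \cite{St1}. Its values are regular in every fiber. For $b\in(T_H/W_H)(F)$ whose image $a\in(T/W)(F)$ is strongly regular, define $O^\kappa_b$ and $SO_b$ as in Section~\ref{sec.orbital}. The base point is $\epsilon(a)$, and $\alpha(X)$ is replaced by $\alpha(\gamma)-1$.

\subsection{The test function}
Let $s\in\sG(k)$ be semisimple, with centralizer $\sM$. The point of the Steinberg section with the same invariants as $s$ is $\sG(k)$-conjugate to $s\exp\nu_s$. Here $\nu_s$ is a principal nilpotent element of $\mathsf m(k)$, unique up to $\sM(k)$-conjugacy. It is the sum of the root vectors of a pinning of $\sM$, again unique up to conjugacy. Using this pinning, Section~\ref{sec.functions} attaches a torus $\sS_{\lambda}$ and a function $f^\sM_{\lambda}$ to each Frobenius-invariant character $\lambda$ of $\pi_0(Z(\sM))$. For a Frobenius-invariant character $\chi$ of $\sZ$, define a class function on $\sG(k)$ by
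\begin{equation}\label{e.groupfunction}
\varphi_\chi(s\exp y)=\sum_{\substack{\lambda|_\sZ=\chi\\ s\in\sS_\lambda}}f^\sM_\lambda(y)\qquad(y\in\mathsf m(k)\text{ nilpotent}).
\end{equation}
This definition is modelled on Lusztig's character formula for character sheaves.

\begin{Thm}\label{thm.group}
Let $H$ be any endoscopic group of $G$, with central character $\chi$, and let $l=|\Delta_\chi|$. For every $b$ as above,
\[
q^{l/2}\,O^\kappa_b(\varphi_\chi)=SO_b(\one_{K_H}).
\]
Moreover, $O_b^\kappa(\varphi_{\chi'})=0$ for $\chi'\ne\chi$.
\end{Thm}

\begin{proof}
All the integrals vanish unless $a$ is integral, so assume that it is. Lift $b$ to $\gamma\in T(\overline F)$, and let $\sigma_T\in W_H\sigma_H$ be the Galois action for which $\gamma$ is rational. Write $\gamma=\dot s\exp Y$, where $\dot s$ is the Teichm\"uller lift of $s\in\sT(\bar k)$ and $Y$ is topologically nilpotent. Set
\[
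\Phi_*=\{\alpha\in\Phi_H\mid\alpha(s)=1\},
\]
and let $W_*$ be its Weyl group. Fix a positive system in $\Phi_*$, and let $\sigma_*$ be the element of $W_*\sigma_T$ preserving it. These data define a quasi-split group $H_*$, and $Y$ defines a point $b_*\in\fc_{H_*}(F)$. Put $\theta_*=(\sigma_0)_*$ and $\sS_*=(\sT^{\theta_*})^0$. We will show that both sides of the asserted identity equal
\begin{equation}\label{e.common}
\begin{cases}SO_{b_*}(\one_{\fk_{H_*}})&\text{if }s\in\sS_*,\\0&\text{otherwise.}\end{cases}
\end{equation}

Suppose that $s\in\sS_*$. A root of $H$ that is trivial on $\sS_*$ would lie in $\Phi_*$. This is impossible, because $\theta_*$ preserves a positive system in $\Phi_*$. So $\theta_*$ fixes a cocharacter that is regular for $\Phi_H$, and hence preserves a positive system in $\Phi_H$. Since $\theta_*\in W_H\theta$, it is $W_H$-conjugate to $\theta$. In this case we choose the lift $\gamma$ so that $\theta_*=\theta$ and $\sS_*=\sS$.

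\smallskip
\emph{The $\kappa$-orbital integral.} Identify the centralizer of $\epsilon(a)$ with $T$ over $\overline F$, in such a way that $\epsilon(a)=\dot s\exp Y$. Then $\dot s\in G(\co)$, and its centralizer $M$ is a connected reductive group over $\co$. Every element of $G(\co)$ that is stably conjugate to $\dot s$ is $G(\co)$-conjugate to it \cite[Proposition 7.1]{Ko1}. Hence $O_b^\kappa(\varphi_{\chi'})$ is the $\kappa$-orbital integral in $M$, based at $Y$, of the function $X\mapsto\varphi_{\chi'}(\dot s\exp X)$.

The pair $(\kappa,\sigma_*)$ is an endoscopic datum for $M$ with group $H_*$, and $M$ satisfies \eqref{e.hyp}. The reduction of $Y$ is $\nu_s$. Lift the pinning of $\sM$ to $\co$. Then $Y$ has the same reduction as the point of the Kostant section with the same invariants. By Hensel's lemma the two are $M(\co)$-conjugate. So Theorem~\ref{thm.main} applies to each term of \eqref{e.groupfunction}, with the correct base point.

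Only one term can contribute, namely the one for the central character $\lambda$ of $H_*$. By its definition, $\lambda$ restricts to $\chi$ on $\sZ$. This proves the vanishing for $\chi'\ne\chi$. By Proposition~\ref{prop.torus}, $\sS_\lambda$ is conjugate to $\sS_*$ in $\sM$. Since $s$ is central in $\sM$, the term for $\lambda$ is present in $\varphi_\chi$ exactly when $s\in\sS_*$. In that case $r-\dim\sS_*=l$. Thus $q^{l/2}O^\kappa_b(\varphi_\chi)$ equals \eqref{e.common}.

\smallskip
\emph{The stable orbital integral.} For each $\tau\in\cw_\sH$, embed $\sS$, with Frobenius $\tau$, as a rational maximal torus of $\sH$. Its centralizer in $\mathbf H_{\bar k}$ is a maximal torus, on whose cocharacters the Galois group acts by $\sigma_\tau=w_\sigma\sigma_H$. Here $w_\sigma$ is a cocycle with values in $W_H$ that is trivial on inertia. Such a cocycle takes values in $W_\sH$, and every such cocycle comes from a unique $\tau$.

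Let $t\in\sS^\tau$, and let $\dot t\in K_H$ be a lift of the same order. The connected centralizer of $\dot t$ in $\mathbf H$ gives a model of a group $H_t$, after an unramified enlargement of $E$. Its reductive quotient is $\sH_t=Z_\sH(t)^0$. The trivial character of $\sH(k)$ is the average of the Deligne--Lusztig characters $R_T(1)$. By the character formula \cite[Theorem 4.2]{DL}, and the equality of the two kinds of Green functions \cite{Ka}, this reads
\[
1=\frac1{|W_\sH|}\sum_{\tau\in\cw_\sH}\sum_{t\in\sS^\tau}\Ind_{\sH_t(k)}^{\sH(k)}\big(t\exp y\mapsto R^{\sH_t}_{\tau,0}(y)\big).
\]

Let $K_+$ and $K_{t,+}$ be the kernels of reduction for $H$ and $H_t$, and let $n$ be an element of the parahoric of $H_t$ with unipotent reduction. The map
\[
K_+\times nK_{t,+}\to\dot tnK_+,\qquad(h,m)\mapsto h\dot tmh^{-1},
\]
has surjective differential modulo $\fp_E$. As in Lemma~\ref{lem.density}, it carries uniform measure to uniform measure. So the induced function, times Haar measure, has the same pushforward to $(T_H/W_H)(F)$ as $R^{\sH_t}_{\tau,0}(X)\,dX$ has under $X\mapsto\dot t\exp X$. The Weyl integration formula now gives
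\begin{equation}\label{e.triples}
SO_b(\one_{K_H})=\frac1{|W_\sH|}\sum_{(\tau,t,b')}SO_{b'}(R^{\sH_t}_{\tau,0}),
\end{equation}
where $b'\in\fc_{H_t}(F)$ is topologically nilpotent and $\dot t\exp b'$ maps to $b$.

Since $\gamma$ is strongly regular, such a triple amounts to an element $\tau\in\cw_\sH$ and a coset $uW_*\subset W_H$ satisfying
\begin{equation}\label{e.conditions}
us\in\sS,\qquad u^{-1}\sigma_\tau u\in W_*\sigma_*\quad\text{for all }\sigma.
\end{equation}
The triple is then $t=us$, with $b'$ the image of $uY$. The second condition says that $t$ and $b'$ are rational. Given \eqref{e.conditions}, the element $u^{-1}\theta u$ of $W_*\theta_*$ preserves a positive system in $\Phi_*$. We may therefore choose $u$ in its coset so that $u^{-1}\theta u=\theta_*$. Then $s\in u^{-1}\sS=\sS_*$. So the sum \eqref{e.triples} is empty if $s\notin\sS_*$.

Suppose that $s\in\sS_*$, so that $\theta_*=\theta$. Then $\sigma_*=\sigma_{\tau_0}$ for some $\tau_0\in\cw_\sH$. We have $W_{\sH_*}=W_*^\theta$ and $\cw_{\sH_*}=W_{\sH_*}\tau_0$. The representative $u$ chosen above lies in $W_\sH$ and is unique modulo $W_{\sH_*}$. Condition \eqref{e.conditions} becomes $u^{-1}\tau u\in\cw_{\sH_*}$. The element $u$ identifies $H_t$ with an inner form of $H_*$, and $b'$ with $b_*$. By Corollary~\ref{cor.models}, applied to the endoscopic group $H_*$ of $M$, the corresponding term is $SO_{b_*}(R^{\sH_*}_{u^{-1}\tau u,0})$. Each element of $\cw_{\sH_*}$ occurs $[W_\sH:W_{\sH_*}]$ times. Therefore
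\[
SO_b(\one_{K_H})=\frac1{|W_{\sH_*}|}\sum_{\tau\in\cw_{\sH_*}}SO_{b_*}(R^{\sH_*}_{\tau,0})=SO_{b_*}(\one_{\fk_{H_*}}).
\]
The last equality is Proposition~\ref{prop.R}(2), since $b_*$ is topologically nilpotent. This agrees with \eqref{e.common}.
\end{proof}

\subsection{Examples and further questions}

\begin{example}
Let $G=SL_2$, and let $H$ be the norm one torus of $F(\sqrt\varpi)$, where $\varpi$ is a uniformizer. Then $\chi$ is nontrivial, $\sL=\sG$, and $\sH$ is trivial. The function $f_\chi$ is supported on the principal nilpotent elements, and its value at $yE_\alpha$ is the Legendre symbol of $y$. The element $Y=y\sqrt\varpi$ of $\fh(F)$ corresponds to $\left(\begin{smallmatrix}0&1\\y^2\varpi&0\end{smallmatrix}\right)$. Theorem~\ref{thm.main} says that the $\kappa$-orbital integral of $f_\chi$ at this element is $1$ if $y\in\co$, and $0$ otherwise.
\end{example}

\begin{example}
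Let $G$ be split and simply connected, and let $E/F$ be a totally ramified cyclic extension of degree $d$. Figure~\ref{fig.table} lists some endoscopic groups split by $E$. In each row $\chi$ has order $d$ and $W_\sH=W_\chi$. So transfer matches the simple objects in the series of $\chi$, one by one, with those in the Springer correspondence of $\sH$. In the first row $\sH$ has the type of the smaller group found in \cite{GPR2}.
\end{example}

\begin{figure}[ht]
\begin{tabular}{|c|c|c|c|c|}
\hline
$G$ & $d$ & Type of $\sL_\chi$ & $H$ & Type of $\sH$\\
\hline\hline
$SL_n$ & $d\mid n$ & $(A_{d-1})^{n/d}$ & $\{h\in GL_{n/d}(E)\mid N_{E/F}\det h=1\}$ & $A_{n/d-1}$\\
\hline
$Sp_{2n}$ & $2$ & $A_1$ & ramified quasi-split $SO_{2n}$ & $B_{n-1}$\\
\hline
$E_6$ & $3$ & $2A_2$ & derived group of type ${}^3D_4$ & $G_2$\\
\hline
$E_7$ & $2$ & $3A_1$ & derived group of type ${}^2E_6$ & $F_4$\\
\hline
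\end{tabular}
\caption{Ramified endoscopic groups and their cuspidal Levi subgroups.}\label{fig.table}
\end{figure}

Several questions remain. In Theorem~\ref{thm.group} the $\kappa$-orbital integral is based at the Steinberg section. The Langlands--Shelstad normalization differs from this by the value of the transfer factor at $\epsilon(a)$, which depends on an $L$-embedding and which we have not evaluated. We have treated only the unit element of the Hecke algebra of $K_H$, and only the cuspidal data supported on principal orbits. Finally, Corollary~\ref{cor.springer}(2) compares weighted point counts on an affine analogue of the extended Springer fibers with point counts on affine Springer fibers of $H$. We expect it to come from an isomorphism in cohomology.

\end{document}
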